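# Recovering a source or a sound speed from one measurement without convexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Stefanov and Uhlmann recover $F$ in a wave source $a(t,x)F(x)$ from one measurement when the medium has a strictly convex foliation and $a(0,\cdot)$ has no zeros. We show that no convexity is needed if $a$ is analytic in $t$ near $t=0$. The metric and the observation set are arbitrary, the time is optimal, and $a(0,\cdot)$ may have zeros. Analyticity cannot be weakened to any Gevrey class, even for the Euclidean wave equation. As an application, every smooth sound speed, trapping or not, is determined by one measurement with a generic smooth initial pressure.

## 1. Background and results

Let $M$ be a smooth manifold without boundary, with a $C^3$ Riemannian metric $g$, not necessarily complete, and distance $d$. Let $L$ be $\Delta_g$ plus a first order operator with locally bounded, time-independent coefficients, and put $P=\partial_t^2-L$. Let $\omega\subset M$ be open and nonempty. We consider real $w\in H^1_{\rm loc}$, $F\in L^2_{\rm loc}$ and continuous $a$ with

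$$Pw=a(t,x)F(x)\ \text{ in }(-T,T)\times M,\qquad w|_{t=0}=0,\qquad w=0\ \text{ on }(-T,T)\times\omega. \tag{1}$$

Write $a_0=a(0,\cdot)$. As in [SU], problems on $(0,T)$ with zero initial data are covered by even reflection, with the hypotheses imposed on the even extension of $a$.

### Previous results

The method of Bukhgeim and Klibanov [BK] gives $F=0$ if $a_0$ has no zeros and a suitable pseudoconvex weight exists; see [IY1, BY]. Stefanov and Uhlmann [SU] replaced the global weight by a strictly convex foliation. They proved uniqueness for sources (Theorem 2.3) and speeds (Theorem 3.3), and Lipschitz stability if in addition all geodesics are visible (Theorem 3.4). To my knowledge theirs remains the most general geometric hypothesis for this problem. It is the one used in the 2026 paper [M].

Partial data on non-convex Euclidean domains are considered in [K]. An arbitrary part of the boundary is allowed in [B], with the coefficient known near the whole boundary. If $a=a(t)$, Duhamel's principle and Tataru's theorem [T] remove all geometric conditions; see [IY2] for the Schrödinger analogue. That reduction fails when $a$ depends on $x$, as it does in coefficient problems. A different approach uses one specially designed singular input [FK]. Zeros of finite order in the initial data have been treated in one space dimension by Imanuvilov and Yamamoto.

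### New results

Call $a$ **time-analytic** if each point of $\operatorname{supp}F$ has a neighborhood $O$ and a $\delta>0$ such that $a$ extends to a bounded function on $\{z\in\mathbb C:|z|<\delta\}\times(O\cap\operatorname{supp}F)$, holomorphic in $z$. Nothing is assumed analytic in $x$, or away from $t=0$.

We replace $a_0\ne0$ by either of the following conditions, where $\operatorname{ord}_x$ is the order of vanishing at $x$.

**(Z1)** Near each zero of $a_0$ in $\operatorname{supp}F$, the function $a_0$ is $C^1$ and $da_0\neq0$.

**(Z2)** $L,a,F,w$ are smooth, and for all $x$ in a neighborhood of $\operatorname{supp}F$,
$$\operatorname{ord}_xa_0<\infty,\qquad \operatorname{ord}_x\partial_t^{2k}a(0,\cdot)\ge\operatorname{ord}_xa_0-2k\quad(k\ge1).$$

**Theorem 1.** Assume (1), with $a$ time-analytic, and assume (Z1) or (Z2). Then $F=0$ on $\{x:d(x,\omega)<T\}$.

This region is optimal by finite speed of propagation. Under (Z1) the theorem also covers zero Cauchy data on any open part $\Gamma$ of a boundary: attach an open set $\omega$ along $\Gamma$ and extend $w$ and $F$ by zero.

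A **speed** is a positive function on $\mathbb R^n$ equal to $1$ outside a compact set.

**Theorem 2.** Let $n\ge2$ and $s>1$. Let $c=c(\rho)$, $\rho=|x|$, be a smooth speed, analytic near some $\rho_0>0$, with $(\rho/c)'(\rho_0)\ne0$. Put $\omega=\{\rho<\rho_0\}$ if this derivative is positive, and $\omega=\{\rho>\rho_0\}$ if it is negative. There are real $F\in C_c^\infty(\mathbb R^n)\setminus\{0\}$ and $a\in C^\infty(\mathbb R^{1+n})$ such that:

- $a$ is even in $t$, $a_0\equiv1$, and locally $|\partial_t^ma|\le C^{m+1}m!^s$ for all $m$;
- the solution of $(\partial_t^2-c^2\Delta)w=aF$ with zero initial data vanishes on $\mathbb R\times\omega$.

So uniqueness fails for $c\equiv1$ with observation in a ball. For suitable $c$ it fails even with observation in the whole exterior for all time.

When a convex foliation exists, simple zeros can be allowed without analyticity.

**Theorem 3.** Assume (1) and (Z1). Let $L$ be smooth, $\partial_t^ja$ continuous and $\partial_t^jw\in H^1_{\rm loc}$ for $j\le2$. Let $\Theta\in C^\infty(M)$, and let $K$ be a compact set containing $\operatorname{supp}F\cap\{\Theta\ge0\}$. Suppose that at each $x\in K$:

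- $d\Theta\ne0$ and $\nabla^2\Theta$ is positive definite on $\ker d\Theta$;
- some curve of length $<T$ from $\omega$ to $x$ lies in $\{\Theta>\Theta(x)\}$ except for its endpoint.

Then $\operatorname{supp}F\cap\{\Theta\ge0\}=\emptyset$.

For a speed $c$ and $f\in C_c^\infty(\mathbb R^n)$, let $u_c$ solve
$$\partial_t^2u=c^2\Delta u,\qquad u(0)=f,\qquad u_t(0)=0.$$
Let $d_c$ be the distance of $c^{-2}dx^2$. For smooth $c$, call $f$ **$c$-analytic** on an open set $O$ if
$$\|(c^2\Delta)^kf\|_{L^2(O')}\le C_{O'}^{k+1}(2k)!\qquad(k\ge0,\ O'\Subset O).$$
This holds if $c$ and $f$ are real analytic on $O$, by the Cauchy–Kovalevskaya theorem. For any smooth $c$ it holds if $f=e^{\varepsilon c^2\Delta}f_0$ on $O$, with $f_0\in L^2$ and $\varepsilon>0$, by the spectral theorem.

**Theorem 4.** Let $c$ be any smooth speed, $K\subset\mathbb R^n$ compact, and $T>\max_Kd_c(\cdot,\omega)$. Consider the implication, for speeds $\tilde c$,
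$$\tilde c=c\text{ outside }K,\quad u_{\tilde c}=u_c\text{ on }(0,T)\times\omega\quad\Longrightarrow\quad\tilde c=c. \tag{2}$$

(a) If $f$ is $c$-analytic and not harmonic on a connected open set $O\supset K$, then (2) holds for all smooth $\tilde c$.

(b) Let $B$ be compact with $K\subset\operatorname{int}B$. In the Fréchet space $C_B^\infty$ of smooth functions supported in $B$, there is a dense $G_\delta$ set of $f$ for which (2) holds for all $C^4$ speeds $\tilde c$.

If $K\subset\overline\Omega$ for a smooth bounded domain $\Omega$, equality on $(0,T)\times\partial\Omega$ implies equality outside $\Omega$, by uniqueness for the exterior Dirichlet problem. Thus Theorem 4 applies to the data of [SU, Theorem 3.3]. It needs neither the foliation nor the condition $\Delta f\ne0$ on $K$ assumed there.

**Corollary 5.** Let $\Omega$ be a smooth bounded strictly convex domain, $c$ a smooth speed equal to $1$ outside $\Omega$, and $K\subset\Omega$ compact. Suppose every unit speed geodesic of $c^{-2}dx^2$ issued from $K$ meets $\partial\Omega$ at some time $|t|<T$. Let $\mathcal A$ be the set of even $a\in C^2([-T,T];C(\overline\Omega))$ with $a_0\neq0$ on $K$. For $a$ in an open dense subset of $\mathcal A$, containing every $a\in\mathcal A$ that is time-analytic on $K$, the solution of $(\partial_t^2-c^2\Delta)w=aF$ with zero initial data satisfies
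$$\|F\|_{L^2}\le C_a\|w_{tt}\|_{L^2((0,T)\times\partial\Omega)},\qquad F\in L^2(K).$$

I do not settle whether (2) holds for *every* smooth $f$ with $\Delta f\neq0$ on $K$. Theorem 2 shows that this cannot follow from a linear theorem for general smooth $a$.

**Origin of the tools.** The passage to imaginary time by a Gaussian transform follows Robbiano [R] and Lebeau [Le]. The absorption of $F$ is the idea of [BK]. Power weights for Fuchsian problems are classical [AB1]. Gluing waves on accumulating shells goes back to the counterexamples to unique continuation of Pliś and Cohen; see also [AB2].

## 2. Reduction to a local statement

We use Tataru's theorem [T] in the following standard form; see also [LL].

> If $U\subset M$ is open, $w\in H^1_{\rm loc}$ solves $Pw=0$ on $(-T,T)\times U$, and $w=0$ on $(-T,T)\times\omega'$ with $\omega'\subset U$ open, then $w=0$ where $|t|+d_U(x,\omega')<T$. Here $d_U$ is the intrinsic distance of $U$.

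Call $x_0\in\operatorname{supp}F$ an **edge point** if there are smooth coordinates $(x',y)$ centered at $x_0$ such that $w=0$ for $y<0$ in a neighborhood of $(t,x)=(0,x_0)$.

**Lemma 6.** If (1) holds and there are no edge points, then $F=0$ where $d(x,\omega)<T$, and $w=0$ where $|t|+d(x,\omega)<T$.

*Proof.* Let $\gamma$ be a curve of length $\ell<T$ starting in $\omega$. Choose $0<r<T-\ell$ so small that closed geodesic balls of radius at most $r$ centered on $\gamma$ are compact with $C^2$ boundary.

Suppose that $p\in\gamma$ and that $w$ vanishes near $(-T',T')\times\{p\}$, where $T'>r$. Then $p\notin\operatorname{supp}F$, since otherwise $p$ would be an edge point. Suppose $r'=d(p,\operatorname{supp}F)<r$. Tataru's theorem gives $w=0$ on $B(p,r')$ for $|t|<T'-r'$. A $C^2$ domain contains a tangent coordinate ball at each boundary point, so a point of $\operatorname{supp}F$ nearest to $p$ is an edge point. This is excluded.

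Hence $F=0$ on $B(p,r)$, and $w=0$ there for $|t|+d(p,x)<T'$. Now move along $\gamma$ in steps of length at most $r/2$. ∎

## 3. An elliptic Carleman estimate

**Lemma 7.** Let $G$ be a $C^3$ metric near the origin, in coordinates $(\zeta,y)$. Let $\mathcal E$ be $\Delta_G$ plus a first order operator with bounded coefficients. For any sufficiently large $\beta$ put
$$\phi=-y+\tfrac\beta2y^2-|\zeta|^2,\qquad \Phi=\tau\phi-\sigma\log y.$$
There are a neighborhood $\mathcal O$ of the origin and constants $C,\tau_0,\sigma_0$ such that
$$\tau^{3/2}\|e^\Phi V\|+\sigma^{3/2}\|y^{-2}e^\Phi V\|+\tau^{1/2}\|e^\Phi\nabla V\|\le C\|e^\Phi\mathcal EV\| \tag{3}$$
for $\tau\ge\tau_0$ and $V$ compactly supported in $\mathcal O$, in each of two cases:

- $\sigma=0$ and $V\in H^2$, with the second term omitted;
- $\sigma\ge\sigma_0$ and $V$ is smooth and supported in $y\geq0$.

*Proof.* By density we may take $V$ smooth, with support in $y>0$ if $\sigma>0$. First let $\mathcal E=\Delta=\Delta_G$ and let $V$ be real. Put
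$$p=\tau+\sigma/y,\qquad\kappa=\beta\tau+\sigma/y^2.$$
For $|y|<1/(2\beta)$ and $|\zeta|$ small, with constants independent of $\beta,\sigma,\tau$,
$$\kappa\ge\beta p,\qquad|\nabla\Phi|\le Cp,\qquad|\langle\nabla\Phi,\nabla y\rangle|\ge p/C,\qquad\nabla^2\Phi=\kappa\,dy^2+O(p),$$
$$|\Delta p|\le Cp^3,\qquad|\Delta^2\Phi|\le C(\beta\tau+\sigma y^{-4})\le C(\tau_0^{-2}+\sigma_0^{-2})\kappa p^2.$$

Let $u=e^\Phi V$. Then $e^\Phi\Delta V=Su+S'u$, where $S=\Delta+|\nabla\Phi|^2$ and $S'=-2\nabla\Phi\cdot\nabla-\Delta\Phi$. Integration by parts gives
$$2(Su,S'u)=\int4\nabla^2\Phi(\nabla u,\nabla u)+\big(4\nabla^2\Phi(\nabla\Phi,\nabla\Phi)-\Delta^2\Phi\big)u^2.$$
For large $\beta,\tau_0,\sigma_0$ it follows that
$$\|e^\Phi\Delta V\|^2\ge\|Su\|^2+c_1\int\kappa p^2u^2-C_1\int p|\nabla u|^2.$$
We also have
$$\int p|\nabla u|^2=-\int pu\,Su+\int\big(p|\nabla\Phi|^2+\tfrac12\Delta p\big)u^2,$$
so $(C_1+1)\int p|\nabla u|^2\le\|Su\|^2+C_2\int p^3u^2$. Since $p^3\le\kappa p^2/\beta$, for large $\beta$ we obtain
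$$\int e^{2\Phi}\big(\kappa p^2V^2+p|\nabla V|^2\big)\le C\|e^\Phi\Delta V\|^2.$$
This extends to complex $V$. Lower order terms are absorbed because $p\ge\tau_0$. Finally, $\kappa p^2\ge\tau^3+\sigma^3y^{-4}$. ∎

At an edge point we apply the lemma to $L$, with weight $\phi_0(x)$, and to $\mathcal E=\partial_s^2+L$, with weight $\phi=\phi_0(x)-s^2$. We use cutoffs $\chi=\chi_0(s)\chi_1(x)$ of small support, equal to $1$ near the origin. On $\{y\ge0\}\cap\operatorname{supp}\chi$ we have $\phi\le0$. On $\{y\ge0\}\cap\operatorname{supp}d\chi$ we have $\phi\le-d_0$ for some $d_0>0$.

## 4. Analyticity of the wave at an edge point

**Lemma 8.** Let $a$ be time-analytic and let $x_0$ be an edge point. For some ball $O'$ about $x_0$, the map $t\mapsto w(t,\cdot)$ extends holomorphically to a disc about $0$, with values in $H^1(O')$. If $w$ is smooth, the same holds in every $H^N(O')$, on a common disc.

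*Proof.* Choose $\delta<1/2$ and a neighborhood $O$ of $x_0$ such that $h=aF$ is holomorphic on $|z|<2\delta$ with values in $L^2(O)$, and $w=0$ on $O\cap\{y<0\}$ for $|t|<2\delta$. Let $\theta\in C_c^\infty(-2\delta,2\delta)$ equal $1$ on $[-\delta,\delta]$. For $\lambda\geq0$ set
$$K_\lambda(z)=\frac{\sin\lambda z}{\pi z}e^{-\lambda z^2},\qquad k_\lambda(z)=\partial_\lambda K_\lambda(z)=\frac1{2\pi}\sum_\pm(1\pm iz)e^{\lambda(\pm iz-z^2)},$$
$$w_\lambda(z,x)=\int k_\lambda(z-t)\theta(t)w(t,x)\,dt.$$
The Fourier transform of $K_\Lambda$ is $1_{[-\Lambda,\Lambda]}$ convolved with the centered Gaussian density of variance $2\Lambda$. It is bounded by $1$ and tends to $1$ pointwise. Hence, on the real axis,
$$\int_0^\Lambda w_\lambda\,d\lambda\to\theta w\quad\text{in }L^2\text{ as }\Lambda\to\infty. \tag{4}$$

The function $w_\lambda$ is entire in $z$ and vanishes for $y<0$. For $|z|\le1$, both $w_\lambda$ and $\partial_zw_\lambda$ are $O(e^{C_1\lambda})$ in $H^1(O)$. Moreover
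$$(\partial_z^2-L)w_\lambda=r_\lambda:=k_\lambda*(\theta h+2\theta'w_t+\theta''w).$$

We claim that $\|r_\lambda(z)\|_{L^2(O)}\le Ce^{-c_1\lambda}$ for small $|z|$, with $c_1=\delta^2/2$. Treat each sign in $k_\lambda$ separately. On $[-\delta,\delta]$ the function convolved with the kernel is $h$, so we can replace this segment by the semicircle $|t|=\delta$, $\mp\operatorname{Im}t\ge0$. On that semicircle, and for real $|t|\ge\delta$, we have $\operatorname{Re}(\mp it-t^2)\le-\delta^2$. The claim follows by continuity of the exponent in $z$.

For small real $t_0$ put $V(s,x)=w_\lambda(t_0+is,x)$. Then $\mathcal EV=-r_\lambda$, so $V\in H^2_{\rm loc}$. By (3) with $\sigma=0$,
$$\|e^{\tau\phi}\chi V\|+\|e^{\tau\phi}\nabla(\chi V)\|\le C\big(e^{-c_1\lambda}+e^{C_1\lambda-d_0\tau}\big).$$
Take $\tau=\tau_0+(C_1+c_1)\lambda/d_0$. Restrict to a fixed neighborhood of the origin on which $\chi=1$ and $\phi>-c_1d_0/(2C_1+2c_1)$. There $\|V\|_{H^1}\le Ce^{-c_1\lambda/2}$, uniformly in $t_0$. Integrating in $t_0$ and using the mean value property gives, for some $\delta'>0$ and $O'$,
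$$\sup_{|z|<\delta'}\|w_\lambda(z)\|_{H^1(O')}\le Ce^{-c_1\lambda/2}.$$
By (4), $\int_0^\infty w_\lambda(z)\,d\lambda$ is the required extension.

If $w$ is smooth, then $\|w_\lambda(z)\|_{H^N(O')}\le C_Ne^{C_1\lambda}$ with $C_1$ independent of $N$. Interpolation then gives exponential decay in every $H^N(O')$. ∎

By analytic continuation, $(\partial_z^2-L)w=aF$ for small complex $z$, and $w(z,x)=0$ for $y<0$. Since $w(0)=0$, we get $w_{zz}(0)=a_0F$.

## 5. Proofs of Theorems 1 and 3

### 5.1. Simple zeros

**Lemma 9.** Let $a$ be time-analytic. Suppose that $a_0(x_0)\neq0$, or that $a_0$ is $C^1$ near $x_0$ with $da_0(x_0)\ne0$. Then $x_0$ is not an edge point.

*Proof.* For $h\in L^2$ supported close to $x_0$ with $a_0h\in H^1$, we have
$$\|h\|_{L^2}\le C\|a_0h\|_{H^1}. \tag{5}$$
This is clear if $a_0(x_0)\ne0$. Otherwise use $a_0$ as a $C^1$ coordinate. On almost every coordinate line, $a_0h$ vanishes where $a_0=0$, because $h\in L^2$. So (5) is Hardy's inequality.

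Suppose that $x_0$ is an edge point, and put $V(s,x)=w_{zz}(is,x)$. By Lemma 8 and elliptic regularity, $V\in H^2_{\rm loc}$, $V=0$ for $y<0$, and
$$V(0,\cdot)=a_0F,\qquad|\mathcal EV|\le C|F|.$$
Let $u=e^{\tau\phi}\chi V$ and $R=\|e^{\tau\phi}\mathcal E(\chi V)\|$. From (3) we get $\|u\|_{H^1}\le C\tau^{-1/2}R$ and $\|\mathcal Eu\|\le C\tau^{1/2}R$. Hence $\|u\|_{H^2}\le C\tau^{1/2}R$. The trace inequality $\|u(0,\cdot)\|_{H^1}^2\le C\|u\|_{H^1}\|u\|_{H^2}$ yields
$$\|u(0,\cdot)\|_{H^1}\le CR. \tag{6}$$
Combine (5) and (6), and integrate the factor $e^{-2\tau s^2}$ in $s$:
$$\|e^{\tau\phi_0}\chi_1F\|\le CR\le C\tau^{-1/4}\|e^{\tau\phi_0}\chi_1F\|+Ce^{-d_0\tau}. \tag{7}$$
Absorb the first term on the right and let $\tau\to\infty$. Then $\chi_1F=0$ where $\phi_0>-d_0$. This contradicts $x_0\in\operatorname{supp}F$. ∎

Lemmas 6 and 9 prove Theorem 1 under (Z1).

### 5.2. Zeros of finite order

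Assume (Z2). We prove by induction on $m$, for all problems (1) at once, that no edge point has $\operatorname{ord}a_0\le m$. Lemma 6 then finishes the proof of Theorem 1. The case $m\leq 1$ is Lemma 9.

Let $x_0$ be an edge point of order $m\ge2$. Then $w=0$ on $(-\delta,\delta)\times\omega'$ for some $\delta>0$ and some open $\omega'$ with $x_0\in\overline{\omega'}$.

Some derivative of $a_0$ of order $m-1$ has nonzero differential at $x_0$. Use it as a new coordinate $y$. On a small coordinate ball $B$ centered at $x_0$, the order of $a_0$ is at most $m$. On $B_\pm=B\cap\{\pm y>0\}$ it is at most $m-1$. Changing the sign of $y$ if necessary, we may assume that $\omega'$ meets $B_-$.

Suppose first that the order is less than $m$ at some point of $B\cap\{y=0\}$. Let $M'$ be the union of $B_+$, $B_-$ and a small ball about that point. If $B$ was chosen small enough, $M'$ has intrinsic diameter less than $\delta/2$. The induction hypothesis and Lemma 6, applied on $M'$, give $F=0$ on $M'$. Hence $F=0$ on $B$, a contradiction.

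So the order is exactly $m$ on $B\cap\{y=0\}$. The same argument applied on $B_-$ gives $F=0$ on $B_-$ and $w=0$ on $(-\delta/2,\delta/2)\times B_-$. Thus Lemma 8 applies in the new coordinates. Put $a_k=\partial_t^{2k}a(0,\cdot)$ and $v_k=\partial_t^{2k}w(0,\cdot)$. By Taylor's formula and (Z2), near $x_0$ and for $y>0$,
$$|a_0|\ge y^m/C,\qquad|a_k|\le C_ky^{m-2k}.$$
The equation gives $v_1=a_0F$ and $Lv_k=v_{k+1}-a_kF$. Therefore
$$|Lv_k|\le|v_{k+1}|+C_ky^{-2k}|v_1|. \tag{8}$$
Fix $N$ with $2N\ge m+2$, and put $V(s,x)=(\partial_z^{2N}w)(is,x)$. Then
$$V(0,\cdot)=v_N,\qquad|\mathcal EV|\le C|F|\le Cy^{2-2N}|v_1|. \tag{9}$$

The functions $v_k$ and $V$ are smooth and supported in $y\ge0$, hence flat at $y=0$. So the norms
$$n_k=\|y^{2k-\sigma}e^{\tau\phi_0}\chi_1v_k\|,\qquad1\le k\le N,$$
are finite, and all commutators with cutoffs contribute at most $C_\sigma e^{-d_0\tau}$.

Let $\sigma\ge\sigma_0+2N$. For $k<N$, apply (3) to $L$ and $\chi_1v_k$, with exponent $\sigma-2k-2$. By (8),
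$$n_k\le C(\sigma-2N)^{-3/2}(n_{k+1}+n_1)+C_\sigma e^{-d_0\tau}.$$
Next apply (3) to $\mathcal E$ and $\chi V$, with exponent $\sigma-2N$. For $u=y^{2N-\sigma}e^{\tau\phi}\chi V$ we have $n_N^2\le2\|u\|\|\partial_su\|$. So by (9),
$$n_N\le C\tau^{-1}n_1+C_\sigma e^{-d_0\tau}.$$
Here $C$ is independent of $\sigma$ and $\tau$. Fix $\sigma$ large and add these inequalities. For all large $\tau$ we obtain $n_1\le C_\sigma e^{-d_0\tau}$. Hence $v_1$, and therefore $F$, vanishes near $x_0$. This contradiction proves Theorem 1. ∎

### 5.3. Proof of Theorem 3

Suppose that $\operatorname{supp}F\cap\{\Theta\ge0\}$ is nonempty, and let $x_0$ maximize $\Theta$ on it. Tataru's theorem in $U=\{\Theta>\Theta(x_0)\}$ shows that $w(t,x)=0$ for $x\in U$ and $(t,x)$ near $(0,x_0)$.

In coordinates centered at $x_0$ put
$$\psi=\Theta-\Theta(x_0)-\varepsilon(t^2+|x|^2),\qquad\phi=e^{\mu\psi}-1.$$
For small $\varepsilon>0$, convexity makes $\{\psi=0\}$ noncharacteristic and strongly pseudoconvex for $P$ at the origin. For large $\mu$, Hörmander's Carleman estimate ([H, §§28.2–28.3]; see also [SU, §2]) gives
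$$\tau\int E(t)\,dt\le C\|e^{\tau\phi}Pv\|^2,\qquad E(t)=\int e^{2\tau\phi}\big(v_t^2+|\nabla v|^2+\tau^2v^2\big)\,dx,$$
for large $\tau$ and smooth $v$ supported near the origin. The energy identity gives
$$E'(t)\le C\tau E(t)+C\int e^{2\tau\phi}|Pv|^2\,dx.$$
Hence $E(0)\le C\|e^{\tau\phi}Pv\|^2$. By Friedrichs' lemma this extends to $v\in H^1$ with $Pv\in L^2$. This is (6), with $P$ in place of $\mathcal E$.

Take $V=w_{tt}$, so that $V(0)=a_0F$ and $|PV|\le C|F|$. Near the origin, $\phi(t,x)\le\phi(0,x)-t^2/C$, and $\phi<0$ on $\operatorname{supp}V\setminus\{0\}$. So (7) holds with $\phi_0=\phi(0,\cdot)$. Thus $F=0$ near $x_0$, a contradiction. ∎

## 6. Speeds and stability

**Proof of Theorem 4.** Let $f$ be $c$-analytic on an open set $O\supset K$. On each $O'\Subset O$ the series
$$u(z)=\sum_k\frac{z^{2k}}{(2k)!}(c^2\Delta)^kf$$
converges in $L^2$ for small $|z|$. Since $(c^2\Delta)^ju=\partial_z^{2j}u$, elliptic regularity makes it holomorphic with values in $C^\infty(O')$. By finite speed of propagation it equals $u_c$ near $\{0\}\times O'$.

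Let $\tilde c$ be a $C^3$ speed satisfying the hypotheses of (2). The even function $w=u_{\tilde c}-u_c$ satisfies (1) with
$$L=\tilde c^2\Delta,\qquad F=\tilde c^2-c^2,\qquad a=\Delta u_c,$$
and $a$ is time-analytic. If (Z1) or (Z2) holds, Theorem 1 gives $F=0$ where $d_{\tilde c}(\cdot,\omega)<T$.

This forces $F=0$ everywhere. Otherwise, follow a curve of $c$-length less than $T$ from $\omega$ until it first meets $\operatorname{supp}F$. Up to that point its lengths in the two metrics agree, which is a contradiction.

*(a)* We check (Z2). We have $\partial_t^{2k}a(0,\cdot)=(\Delta\circ c^2)^ka_0$, which gives the inequality between orders.

The function $b(s,x)=c^2\Delta u(is,x)$ is even in $s$ and solves $(\partial_s^2+c^2\Delta)b=0$. If $a_0=\Delta f$ vanishes to infinite order at $x\in O$, then so does $b$ at $(0,x)$. By Aronszajn's strong unique continuation theorem [A], $b=0$ near that point. So the set of infinite order zeros of $\Delta f$ is open and closed in $O$. It is empty because $f$ is not harmonic on $O$.

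*(b)* Consider the speeds equal to $c$ outside $K$ that satisfy
$$\|\tilde c\|_{C^4}\le N,\qquad\tilde c\ge1/N,\qquad\|\tilde c-c\|_\infty\ge1/N.$$
Their closure $\mathcal C_N$ in $C^3$ is compact and does not contain $c$. Let $\mathcal B_N$ be the set of $f\in C_B^\infty$ for which some $\tilde c\in\mathcal C_N$ gives the same data as $c$. The energy estimate shows that $(\tilde c,f)\mapsto u_{\tilde c}\in L^2((0,T)\times\mathbb R^n)$ is continuous. Hence $\mathcal B_N$ is closed.

Choose $\chi\in C_c^\infty(\operatorname{int}B)$ equal to $1$ near $K$, and a smooth $h$ with $c^2\Delta h=1$ near $K$. Given $f\in C_B^\infty$, put
$$f_{\varepsilon,\eta}=(1-\chi)f+\chi\big(e^{\varepsilon c^2\Delta}f+\eta h\big).$$
These functions are $c$-analytic near $K$, and they tend to $f$ in $C_B^\infty$ as $\varepsilon\downarrow0$, $\eta\to0$. Near $K$,
$$c^2\Delta f_{\varepsilon,\eta}=c^2\Delta e^{\varepsilon c^2\Delta}f+\eta.$$
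By Sard's theorem, (Z1) holds for almost every $\eta$. For such $\eta$, the first part of the proof shows that $f_{\varepsilon,\eta}\notin\mathcal B_N$. So each $\mathcal B_N$ is nowhere dense, and Baire's theorem proves (b). ∎

**Proof of Corollary 5.** The proof of [SU, Theorem 3.4] establishes two facts without using the foliation. First, the operator $F\mapsto w_{tt}|_{(0,T)\times\partial\Omega}$ is bounded in $L^2$ and depends continuously on $a\in\mathcal A$. Second,
$$\|F\|\le C\|w_{tt}\|_{L^2((0,T)\times\partial\Omega)}+C\|\mathcal KF\|,$$
with $\mathcal K$ compact.

Visibility implies $d_c(x,\partial\Omega)<T$ on $K$. So for time-analytic $a$, Theorem 1 with $\omega=\mathbb R^n\setminus\overline\Omega$ shows that the operator is injective. The usual compactness argument removes $\mathcal K$. The resulting estimate persists under small perturbations of $a$. Finally, even polynomials in $t$ with coefficients in $C(\overline\Omega)$ are dense in $\mathcal A$. ∎

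## 7. Proof of Theorem 2

We place radial and rapidly oscillating sources on alternating thin shells. Each wave is cut off on the next shell, and the error is absorbed into $a$.

### 7.1. A lemma on the sphere

**Lemma 10.** For $k\ge2$ there are a real spherical harmonic $Y$ of degree $k$ on $S^{n-1}$ and a real spherical polynomial $Z$ of degree at most $2k$ with the following properties: $|Y|\le1$, $|Z|\le k^C$, and $YZ-1$ is orthogonal to all harmonics of degree less than $k$. Here $C$ depends only on $n$.

*Proof.* Let $Y=Y(\vartheta)$ be the zonal harmonic with $Y(0)=1$, and put $\nu^2=k(k+n-2)$. Then $|Y|\le1$ and
$$Y''+(n-2)\cot\vartheta\,Y'+\nu^2Y=0.$$
Let $e=Y^2+\nu^{-2}Y'^2$. The equation shows that $e\sin^{2n-4}\vartheta$ is nondecreasing on $(0,\pi/2]$. Bernstein's inequality gives $Y\ge1/2$ for $\vartheta\le1/(2k)$. By parity, $e\ge k^{-C}$ on $[0,\pi]$. Since $|Y''|\le k^2$, Taylor's formula shows that every ball of radius $1/(2k)$ contains a point where $|Y|\ge k^{-C}$.

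Let $p$ be a spherical polynomial of degree less than $k$. By Bernstein's inequality, $|p|\ge\|p\|_\infty/2$ on some such ball. So $\|Yp\|_\infty\ge k^{-C}\|p\|_\infty$. The $L^2$ and $L^\infty$ norms are comparable up to $k^C$ in degree at most $2k$. Hence $\|Yp\|_2\ge k^{-C}\|p\|_2$.

There is therefore a real $p$ of degree less than $k$, with $\|p\|_\infty\le k^C$, such that $\int Y^2pp'=\int p'$ for all $p'$ of degree less than $k$. Take $Z=Yp$. ∎

For $n=2$ one can simply take $Y=\cos k\vartheta$ and $Z=2Y$.

### 7.2. The construction

Let $r=\pm(\rho-\rho_0)$, with the sign chosen so that $\omega=\{r<0\}$. The function $U=c^2/\rho^2$ is analytic near $r=0$ and satisfies $dU/dr<0$ there. Let $A=-c^2\Delta$. It is self-adjoint on $L^2(c^{-2}dx)$, whose norm we denote by $\|\cdot\|$. Let $\mathcal Wh$ be the solution of $Pw=h$ with zero data at $t=0$.

Fix exponents with
$$1<s_0<s,\qquad1/s<\gamma<\alpha<\alpha'<1/s_0.$$
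For $j\ge j_0$, with $j_0$ large, put $k=k_j=2^j$ and $\varepsilon_j=e^{-k^\gamma}$. Let $Y_j,Z_j$ be given by Lemma 10 for this $k$. By Bernstein's inequality, each of their derivatives is polynomially bounded in $k$.

Let $I_i$ be the shell $1/(i+1)\le r\le1/i$, and let $I_i'$ be its middle third. By rescaling two fixed smooth functions, choose:

- $\psi_i(r)\ge0$, supported in the interior of $I_i$ and equal to $1$ on $I_i'$, with $|\psi_i^{(l)}|\le(Ci^2)^ll!^{s_0}$ for all $l\ge0$;
- $\chi_i(r)$, equal to $0$ for $r$ below $I_i'$ and to $1$ for $r$ above $I_i'$.

Define
$$p_j=\mathcal W\psi_{2j},\qquad S_j=[A,\chi_{2j+1}]p_j,\qquad G_j=S_j(Y_jZ_j-1),$$
$$q_j=\mathcal W(\psi_{2j+1}Y_j+\varepsilon_jG_j),\qquad R_j=[A,\chi_{2j+2}]q_j.$$
All these functions are real, smooth and even in $t$. The function $S_j$ is radial and supported in $I'_{2j+1}$, and $R_j$ is supported in $I'_{2j+2}$. Both vanish near $t=0$, by finite speed of propagation. The wave $q_j$ contains only harmonics of degree at least $k$. Set
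$$F=\sum_j\big(\varepsilon_j^2\psi_{2j}+\varepsilon_j\psi_{2j+1}Y_j\big),\qquad w=\sum_j\big(\varepsilon_j^2\chi_{2j+1}p_j+\varepsilon_j\chi_{2j+2}q_j\big),$$
$$a=1+\sum_j\varepsilon_j\big(S_jZ_j+\varepsilon_{j+1}^{-2}R_j\big).$$
We have $F=\varepsilon_jY_j$ on $I'_{2j+1}$ and $F=\varepsilon_{j+1}^2$ on $I'_{2j+2}$. So, term by term,
$$Pw=F+\sum_j\big(\varepsilon_j^2S_jY_jZ_j+\varepsilon_jR_j\big)=aF.$$
Also $F\ne0$, $a_0=1$, and $w$ has zero initial data and vanishes for $r\le0$. It remains to prove convergence and the Gevrey bound.

### 7.3. Upper bounds

Call a sequence $h_j(t,x)$ **moderate** if for all $T,N$ there is $C$ such that
$$\sup_{|t|\le T}\|\partial_t^mh_j(t)\|_{H^N}\le C^{m+1}m!^s\exp(Ck_j^{1/s})\qquad\text{for all }m,j.$$

Let $i\in\{2j,2j+1\}$. Let $Y$ be a spherical harmonic with eigenvalue $\nu^2\ge0$ and $|Y|\le1$. Let $J\ge1$ and $\mu=C_0j^2J^{s_0}$, with $C_0$ large and fixed. We claim that
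$$\|A^m(\psi_iY)\|\le C\Big(\nu^2\big(\max_{I_i}U+CJ^{1-s_0}\big)+C\mu^2\Big)^m,\qquad0\le m\le J. \tag{10}$$

For $h(r)$ supported in $I_i$ and $l\le2J$, put $|h|_l=\max_{e\le l}\mu^{-e}\sup|h^{(e)}|$. Then $|\psi_i|_{2J}\le1$ and $|h'|_{l-1}\le\mu|h|_l$. If $b$ is analytic near $r=0$, Leibniz' rule gives
$$|bh|_l\le\Big(\max_{I_i}|b|+\sum_{e\ge1}(CJ/\mu)^e\Big)|h|_l.$$
On the radial factor, $A$ acts as $-c^2\partial_\rho^2-(n-1)c^2\rho^{-1}\partial_\rho+\nu^2U$. Its norm from $|\cdot|_l$ to $|\cdot|_{l-2}$ is therefore at most the bracket in (10). This proves the claim.

Take $J=m$ in (10), and use
$$k^m\le m!^se^{sk^{1/s}},\qquad(j^2m^{s_0})^m\le C^mm!^s\exp\big(Cj^{2/(s-s_0)}\big).$$
For $h=\psi_{2j}$ or $h=\psi_{2j+1}Y_j$ we obtain
$$\|A^mh\|\le C^{m+1}(2m)!^se^{Ck^{1/s}}.$$
Since $\mathcal Wh=A^{-1}(1-\cos t\sqrt A)h$, the spectral theorem and elliptic regularity show that $p_j$ and $\mathcal W(\psi_{2j+1}Y_j)$ are moderate. Hence so are $S_j$, $S_jZ_j$ and $G_j$. As $G_j$ vanishes near $t=0$, we have $\partial_t^m\mathcal WG_j=\mathcal W\partial_t^mG_j$. So $q_j$ and $R_j$ are moderate too.

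### 7.4. The oscillating wave is small on the next shell

We use an Agmon-type estimate. Fix $T$, and let $|t|\le T$. Put $\nu^2=k(k+n-2)$ and $U_*=\max_{I_{2j+1}}U$. Since $dU/dr<0$, there is $c_0>0$ such that, with $\delta=c_0j^{-2}$,
$$U\ge U_*+3\delta\quad\text{on }\operatorname{supp}\psi_{2j+2}.$$
Let $E_l=\nu^2(U_*+l\delta)$, $J=\lceil k^{\alpha'}\rceil$ and $Q_m=(-\partial_t^2)^mq_j(t)$. Since $s_0>1$ and $\alpha's_0<1$, both $J^{1-s_0}$ and $\mu^2/\nu^2$ are $o(\delta)$. Thus for $m\le J$, (10) gives
$$\|\partial_t^{2m}\mathcal W(\psi_{2j+1}Y_j)\|\le C_TE_1^m,$$
$$\|\partial_t^{2m}\mathcal WG_j\|\le C_Tk^C\sup_{|t|\le T}\|\partial_t^{2m}p_j\|_{H^1}\le C_Tk^C(C\mu^2)^m.$$
Therefore
$$\|Q_m\|\le C_Tk^CE_1^m,\qquad0\le m\le J. \tag{11}$$

Let $b=\exp(2k^\alpha\psi_{2j+2})-1$. For large $j$ we have $c^2|\nabla b|^2\le\nu^2\delta(b^2+1)$, because $\alpha<1$. On $\operatorname{supp}b$ we have $AQ_m=Q_{m+1}$. Since $bQ_m$ contains only harmonics of degree at least $k$, its angular derivatives give
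$$\int|\nabla(bQ_m)|^2\,dx\ge\nu^2\int\rho^{-2}(bQ_m)^2\,dx\ge E_3\|bQ_m\|^2.$$
Hence
$$(bQ_m,bQ_{m+1})=\int\big(|\nabla(bQ_m)|^2-|\nabla b|^2Q_m^2\big)\,dx\ge E_2\|bQ_m\|^2-\nu^2\delta\|Q_m\|^2.$$
It follows that $\|bQ_m\|\le E_2^{-1}\|bQ_{m+1}\|+\|Q_m\|$. Iterating $J$ times and using (11),
$$\|bQ_0\|\le C_Tk^C\big(J+e^{2k^\alpha}(E_1/E_2)^J\big)\le C_Tk^{C'}.$$
The last step uses $(E_1/E_2)^J\le\exp(-k^{\alpha'}/(Cj^2))$ and $\alpha<\alpha'$. On $I'_{2j+2}$ we have $b=e^{2k^\alpha}-1$. Consequently
$$\sup_{|t|\le T}\|R_j(t)\|_{H^{-1}}\le C_Te^{-k^\alpha}.$$

Since $R_j$ is moderate, interpolation between $H^{-1}$ and $H^{2N+1}$ gives
$$\sup_{|t|\le T}\|R_j(t)\|_{H^N}\le C\exp(-k^\alpha/2+Ck^{1/s}).$$
Multiply $R_j$ by a time cutoff of Gevrey class $s$, and apply the Landau–Kolmogorov inequality
$$\|h^{(m)}\|_\infty\le2\|h\|_\infty^{1/2}\|h^{(2m)}\|_\infty^{1/2}$$
for $H^N$-valued functions on $\mathbb R$. As $T$ was arbitrary, $e^{k^\alpha/4}R_j$ is moderate.

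Since $\gamma<\alpha$, the sequence $\varepsilon_{j+1}^{-2}R_j$ is moderate. So each of the series defining $F$, $w$ and $a-1$ has the form $\sum\varepsilon_jh_j$ with $h_j$ moderate. Since $\gamma>1/s$, these series converge in $C^\infty$, and locally $|\partial_t^ma|\le C^{m+1}m!^s$. This proves Theorem 2. ∎
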